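\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\dual}{D}
\newcommand{\Dfd}{\operatorname{D_{fd}}}
\newcommand{\Clu}{\mathcal{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\Ga}{\Gamma}
\newcommand{\tGa}{\widetilde{\Gamma}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\newcommand{\ra}{\rightarrow}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
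\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title{A Morita theorem for $2$-Calabi-Yau categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an algebraic $2$-Calabi-Yau triangulated category with a cluster-tilting object is determined by the endomorphism algebra $\La$ of that object together with one class in the Hochschild homology group $\HH_3(\La)$. The algebra alone does not suffice: we construct uncountably many pairwise non-equivalent generalized cluster categories with the same $\La$. Over the complex numbers we deduce that the cluster category of every canonical algebra is determined by its standard cluster-tilted algebra, and that $\La$ is a Jacobian algebra whenever it is positively graded. No Calabi-Yau structure on an enhancement is assumed.
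\end{abstract}
\maketitle
\sloppy

\section{Introduction}

Cluster categories of hereditary algebras~\cite{BMRRT}, of canonical algebras~\cite{BKL} and of Jacobi-finite quivers with potential~\cite{Am1} are algebraic $2$-Calabi-Yau triangulated categories with a cluster-tilting object. Let $\Clu$ be such a category, $T$ a cluster-tilting object and $\La=\End_\Clu(T)$. Keller and Reiten~\cite{KR2} proved that $\La$ determines $\Clu$ if $\La$ is hereditary. Their theorem raised the question of what determines $\Clu$ in general, see~\cite{Am2}. For self-injective $\La$ the algebra again suffices, by the theorem of Jasso and Muro~\cite{JM} which settled the Donovan-Wemyss conjecture~\cite{JKM}. The general recognition theorems of Amiot-Oppermann~\cite{AO} and Keller-Liu~\cite{KL} assume additional structure, namely a graded covering of $\Clu$ or a Calabi-Yau structure on its enhancement.

In this paper we answer the question for arbitrary $\La$. An enhancement of $\Clu$ defines a class $\xi\in\HH_3(\La)$, unique up to a central unit, and the pair $(\La,\xi)$ determines $\Clu$, see Theorem~\ref{thm:morita}. This holds in every characteristic and uses the Calabi-Yau property only as a bifunctorial duality. The self-injective case follows in a few lines. The statement is modelled on Hendriks' classification~\cite{He} of three-dimensional Poincar\'e complexes by the fundamental group, the orientation character and the image of the fundamental class in group homology.

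Our second main result says that $\xi$ cannot be omitted. There is a Jacobian algebra, whose quiver has seven vertices and no loops or $2$-cycles, which belongs to uncountably many non-equivalent categories $\Clu$, see Theorem~\ref{thm:family}. The example also shows that a Jacobian algebra does not determine its mutations, which answers a question from~\cite[\S12]{DWZ}.

The class $\xi$ amounts to a system of relations for $\La$ which is closed, as a non-commutative $1$-form, modulo the square of the ideal of relations. This yields a criterion for $\Clu$ to come from a quiver with potential, see Theorem~\ref{thm:closed}. Over $\CC$ we deduce that $\La$ is Jacobian if it is positively graded, see Theorem~\ref{thm:graded}, and we extend the theorem of Keller and Reiten to all canonical algebras, see Theorem~\ref{thm:canonical}.

\section{Basic Results}

\noindent
We work over an algebraically closed field $k$ and write $\dual$ for the $k$-dual.

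\subsection*{The connective endomorphism algebra}

A \emph{$2$-Calabi-Yau pair} $(\Clu,T)$ consists of a Hom-finite, idempotent complete, algebraic triangulated $k$-category $\Clu$ with bifunctorial isomorphisms $\dual\Hom(X,Y)\simeq\Hom(Y,X[2])$, and a basic cluster-tilting object $T$ such that $\La=\End_\Clu(T)$ is connected. The center $Z$ of $\La$ is then local. Two pairs are \emph{equivalent} if there is a triangle equivalence matching the given objects. We use from~\cite{KR1} that each object of $\Clu$ is the cone of a morphism in $\add T$, and that $\Hom_\Clu(T,-)\colon\Clu\ra\md\La$ is dense.

We fix an enhancement, that is, a dg $k$-algebra $\tGa$ and an identification $\Clu=\per\tGa$ with $T=\tGa$. Let $\Ga=\tau_{\leq0}\tGa$, let $p\colon\Ga\ra\La$ be the projection, and put
$$
G=-\Lt_\Ga\tGa\colon\per\Ga\ra\Clu .
$$
Each $\Ho^n(\Ga)$ is finite dimensional. The cohomology of $\tGa/\Ga$ lies in degrees $\geq2$, and in degree two it is the bimodule $\dual\La$. We denote by $\Dfd(\Ga)$ the derived category of dg modules with finite dimensional total cohomology. Its standard heart is $\md\La$.

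The next three statements are essentially known, compare~\cite{KR1,KL}. We prove them in the form needed here.

\begin{Lemma}\label{lem:perfect}
Each $M\in\md\La$ belongs to $\add\Ga*\add\Ga[1]*\add\Ga[2]*\add\Ga[3]$ and satisfies $GM=0$.
\end{Lemma}

\begin{proof}
Each $Y\in\Clu$ has the form $GX$ with $X\in\add\Ga*\add\Ga[1]$. The cone of $X\ra GX$ has cohomology in degrees $\geq1$, so that $X\simeq\tau_{\leq0}Y$ over $\Ga$. The same argument for $Y[-1]$ gives $\tau_{\leq-1}Y\in\add\Ga[1]*\add\Ga[2]$, and both $G\tau_{\leq-1}Y$ and $G\tau_{\leq0}Y$ map isomorphically to $Y$. Now choose $Y$ with $\Ho^0(Y)=M$. Then $M$ is the cone of $\tau_{\leq-1}Y\ra\tau_{\leq0}Y$.
\end{proof}

\subsection*{Recovering $\Clu$ from $\Ga$}

\begin{Proposition}\label{prop:recover}
The functor $G$ induces an equivalence $\per\Ga/\Dfd(\Ga)\simeq\Clu$.
\end{Proposition}

\begin{proof}
The induced functor exists by Lemma~\ref{lem:perfect}, and it is dense. The morphisms $\tau_{\leq-j}\Ga\ra\Ga$ are cofinal among the morphisms to $\Ga$ with cone in $\Dfd(\Ga)$. For fixed $n$ and large $j$ we have
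$$
\Hom_\Ga(\tau_{\leq-j}\Ga,\Ga[n])=\Hom_\Ga(\tau_{\leq-j}\Ga,\tGa[n])=\Hom_\Clu(T,T[n]),
$$
first for degree reasons and then by adjunction. Thus the functor is fully faithful on the shifts of a generator, hence fully faithful.
\end{proof}

\subsection*{Duality}

\begin{Proposition}\label{prop:duality}
There are isomorphisms $\Hom_\Ga(M,N[3])\simeq\dual\Hom_\Ga(N,M)$, natural in $M\in\md\La$ and $N\in\per\Ga$.
\end{Proposition}

\begin{proof}
Since $GM=0$ we have $\RHom_\Ga(M,\Ga)\simeq\RHom_\Ga(M,\tGa/\Ga)[-1]$. This complex has no cohomology below degree three, and in degree three its cohomology is the left $\La$-module $\Hom_\La(M,\dual\La)=\dual M$. By Lemma~\ref{lem:perfect} it has no cohomology in higher degrees. Therefore
$$
\RHom_\Ga(M,N[3])\simeq N\Lt_\Ga\dual M\simeq\dual\RHom_\Ga(N,M).\qedhere
$$
\end{proof}

In particular, for simple $\La$-modules $S$ and $S'$ the space $\Ext^n_\Ga(S,S')$ vanishes for $n>3$, and the Yoneda product is a perfect pairing
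\begin{equation}\label{eq:pairing}
\Ext^1_\Ga(S',S)\times\Ext^2_\Ga(S,S')\ra\Ext^3_\Ga(S,S)\simeq k .
\end{equation}
As for any heart, $\Ext^n_\La\ra\Ext^n_\Ga$ is bijective for $n\leq1$ and injective for $n=2$.

\subsection*{The fundamental class}

For a finite dimensional $\La$-bimodule $X$ we write $\Ho_n(\Ga,X)$ and $\Ho^n(\Ga,X)$ for Hochschild homology and cohomology. Recall that $\Ho^n(\Ga,\dual X)=\dual\Ho_n(\Ga,X)$ and $\Ho^n(\Ga,\Hom_k(M,N))=\Ext^n_\Ga(M,N)$.

\begin{Proposition}\label{prop:class}
The spaces $\Ho_n(\Ga,X)$ and $\Ho^n(\Ga,X)$ vanish for $n>3$. There is a class $[\Ga]\in\Ho_3(\Ga,\La)$, unique up to a unit of $Z$, such that
$$
\Hom_{\La^e}(\La,X)\ra\Ho_3(\Ga,X),\quad g\mapsto g_*[\Ga],
$$
is bijective for all $X$.
\end{Proposition}

\begin{proof}
The simple bimodules are the $\Hom_k(S,S')$, so the first assertion follows by induction on the length. Hence $\Ho_3(\Ga,-)$ is left exact. Proposition~\ref{prop:duality} gives $\Ho_3(\Ga,\Hom_k(M,N))\simeq\Hom_\La(M,N)$, naturally in $M$ and $N$. For $M=\La$ and $N=\dual\La$ this says that $\Ho_3(\Ga,-)$ and $\Hom_{\La^e}(\La,-)$ agree on an injective cogenerator, compatibly with all its endomorphisms. Being left exact, the two functors are isomorphic. Now apply the Yoneda lemma.
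\end{proof}

We call $\xi=p_*[\Ga]\in\HH_3(\La)$ the \emph{fundamental class} of the enhanced pair $(\Clu,T)$.

\begin{Lemma}\label{lem:nondeg}
For each simple bimodule $X$ the map $\xi\cap-\colon\Ho^2(\La,X)\ra\Ho_1(\La,X)$ is injective. If $\La$ is not hereditary and $\xi=v\zeta$ with $v\in Z$ and $\zeta\in\HH_3(\La)$, then $v$ is a unit.
\end{Lemma}

\begin{proof}
Let $X=\Hom_k(S,S')$ and $0\neq f\in\Ext^2_\La(S,S')$. By~\eqref{eq:pairing} there is $g\in\Ext^1_\La(S',S)$ with $p^*(gf)\neq0$. The dual of $\Ext^3_\Ga(S,S)$ is $\Ho_3(\Ga,\End_kS)$, which is spanned by the image of $[\Ga]$. Hence $\langle g,\xi\cap f\rangle=\pm\langle gf,\xi\rangle\neq0$. If $\La$ is not hereditary, such an $f$ exists for some $X$. A non-unit $v$ annihilates $X$ and would give $\xi\cap f=\zeta\cap vf=0$.
\end{proof}

\section{Lifting of isomorphisms}

\noindent
In this section $(\Clu',T')$ is a second enhanced pair, with data $\Ga'$, $p'$, $\La'$ and $\xi'$. In the two lemmas we identify $\La'$ with $\La$ by a given isomorphism. A \emph{lifting} is a morphism $\Ga\ra\Ga'$ in the homotopy category of dg algebras which induces the identity on $\Ho^0$.

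\subsection*{Invertibility of liftings}

\begin{Lemma}\label{lem:invertible}
If $\La$ is not hereditary, then each lifting $f$ is a quasi-isomorphism.
\end{Lemma}

\begin{proof}
Write $f_*[\Ga]=v[\Ga']$ with $v\in Z$. Then $\xi=v\xi'$, so $v$ is a unit by Lemma~\ref{lem:nondeg}. By Proposition~\ref{prop:class} the map
$$
f^*\colon\Ext^n_{\Ga'}(S,S')\ra\Ext^n_\Ga(S,S')
$$
is bijective for $n=3$. It is bijective for $n\leq1$ and $n>3$, and hence, by~\eqref{eq:pairing}, also for $n=2$.

Thus the cone of the counit $S\Lt_\Ga\Ga'\ra S$ is a perfect $\Ga'$-module without non-zero morphisms to shifts of simple modules. Looking at its highest cohomology we see that it is zero. Consequently the unit $S\ra S\Lt_\Ga\Ga'$ is invertible, that is, $S\Lt_\Ga\operatorname{cone}(f)=0$ for all $S$. If $\operatorname{cone}(f)$ were non-zero, its highest cohomology would be a non-zero finite dimensional left $\La$-module $N$ with $S\otimes_\La N=0$ for all $S$. This is impossible.
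\end{proof}

\subsection*{Existence of liftings}

\begin{Lemma}\label{lem:exist}
A lifting exists if $\xi\in Z\xi'$, and also if $\Ho^{-1}(\Ga')=0$.
\end{Lemma}

\begin{proof}
Put $\Ga'_n=\tau_{\geq-n}\Ga'$ and $X_n=\Ho^{-n}(\Ga')$. Then $\Ga'$ is the homotopy limit of the $\Ga'_n$, and for $n\geq1$ the map $\Ga'_n\ra\Ga'_{n-1}$ is a square-zero extension by $X_n[n]$, see~\cite[\S7.4.1]{Lu}. It has a class $\kappa_n\in\Ho^{n+2}(\Ga'_{n-1},X_n)$, and a morphism $\Ga\ra\Ga'_{n-1}$ lifts to $\Ga'_n$ precisely if the pull-back of $\kappa_n$ vanishes.

We start with $p\colon\Ga\ra\La=\Ga'_0$. For $n\geq2$ the group $\Ho^{n+2}(\Ga,X_n)$ is zero by Proposition~\ref{prop:class}. So the only obstruction is $p^*\kappa_1\in\Ho^3(\Ga,X_1)$, which settles the case $X_1=0$. Now let $\xi=u\xi'$. Since $p'$ lifts to $\Ga'_1$ we have $p'^*\kappa_1=0$. For each bimodule map $g\colon\La\ra\dual X_1$ we get
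$$
\langle p^*\kappa_1,g_*[\Ga]\rangle=\langle\kappa_1,g_*\xi\rangle=\langle\kappa_1,(gu)_*\xi'\rangle=\langle p'^*\kappa_1,(gu)_*[\Ga']\rangle=0 .
$$
The classes $g_*[\Ga]$ exhaust $\Ho_3(\Ga,\dual X_1)$, hence $p^*\kappa_1=0$.
\end{proof}

\subsection*{The Morita theorem}

\begin{Theorem}\label{thm:morita}
Let $(\Clu,T)$ and $(\Clu',T')$ be enhanced $2$-Calabi-Yau pairs. Assume that some algebra isomorphism $\La\ra\La'$ sends $\xi$ to $\xi'$, up to a central unit. Then the pairs are equivalent. If $\La$ is not hereditary, such an isomorphism exists if and only if $\Ga$ and $\Ga'$ are quasi-isomorphic.
\end{Theorem}

\begin{proof}
If $\La$ is hereditary, both pairs are equivalent to the cluster category of $\La$ with its standard object, by~\cite{KR2}. Otherwise Lemmas~\ref{lem:exist} and~\ref{lem:invertible} yield a quasi-isomorphism $\Ga\simeq\Ga'$, and Proposition~\ref{prop:recover} applies. Conversely, a quasi-isomorphism preserves the fundamental class up to a unit by Proposition~\ref{prop:class}.
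\end{proof}

\begin{Corollary}
All $2$-Calabi-Yau pairs with endomorphism algebra $\La$ are equivalent if $\HH_3(\La)$ is a cyclic $Z$-module, or if $\La$ is self-injective.
\end{Corollary}

\begin{proof}
We may assume that $\La$ is not hereditary. In the first case $\xi$ and $\xi'$ are generators by Lemma~\ref{lem:nondeg}, hence differ by a unit. In the second case the triangle $\tau_{\leq-1}\Ga'\ra\Ga'\ra\La$ and Proposition~\ref{prop:duality} give
$$
\Hom_\La(\Ho^{-1}(\Ga'),N)=\Ext^2_{\Ga'}(\La,N)=\dual\Ext^1_\La(N,\La)=0
$$
for all $N\in\md\La$. Hence $\Ho^{-1}(\Ga')=0$, and the two lemmas apply again.
\end{proof}

\begin{Remark}
The self-injective case is due to Jasso and Muro~\cite{JM}, who treat more generally categories with a $d\mathbb{Z}$-cluster-tilting object. They also use obstruction theory, for $A_\infty$-structures on the periodic algebra $\Ho^*(\tGa)$.
\end{Remark}

\section{Relationship to quivers with potential}

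\noindent
From now on $k=\CC$.

\subsection*{Almost closed forms}

Write $\La=F/I$, where $F=kQ$ has arrow ideal $\mm$ and $I$ is admissible. Paths are composed from left to right. A \emph{form} is a family $r=(r_a)$ in $I$, indexed by the arrows, where $r_a$ runs from the target of $a$ to its source. We call $r$ \emph{closed} if
$$
\rho(r)=\sum_a(ar_a-r_aa)
$$
is zero and, borrowing a term of Behrend~\cite{Be}, \emph{almost closed} if $\rho(r)\in I^2$. If $r$ is closed, then $\sum ar_a$ is invariant under rotation. Dividing its component of length $\ell$ by $\ell$ we obtain a potential $W$ with cyclic derivatives $\partial_aW=r_a$.

There is an exact sequence of bimodules
\begin{equation}\label{eq:syzygy}
0\ra I/I^2\ra P_1\ra P_0\ra\La\ra0,
\end{equation}
where $P_0$ and $P_1$ are projective on the vertices and on the arrows. It gives $\HH_3(\La)\simeq\Ho_1(\La,I/I^2)$. Computing the latter group by~\eqref{eq:syzygy} once more, we identify $\HH_3(\La)$ with the space of almost closed forms, modulo the forms with entries in $I^2$ and the forms
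\begin{equation}\label{eq:boundary}
r_a=\sum_{v=v'av''}v''uv',\qquad u,v\in I .
\end{equation}
Here the sum is extended linearly from paths $v$, and $uv$ is a combination of cycles. The form~\eqref{eq:boundary} has $\rho(r)=vu-uv$. By Quillen's description of the cyclic homology of $F/I$, the classes of closed forms constitute the image of Connes' operator $B\colon\HC_2(\La)\ra\HH_3(\La)$, see~\cite{Qu,CQ}.

\begin{Lemma}\label{lem:generate}
If $r$ represents a fundamental class, then the $r_a$ span $I/(\mm I+I\mm)$.
\end{Lemma}

\begin{proof}
For a simple bimodule $X$ we have $\Ho^2(\La,X)=\Hom_{\La^e}(I/I^2,X)$, and $\xi\cap f$ is represented, up to sign, by the family $(f(r_a))$. By Lemma~\ref{lem:nondeg} no non-zero $f$ annihilates all the $r_a$.
\end{proof}

\subsection*{Generalized cluster categories}

Let $W$ be a potential without terms of length less than three whose completed Jacobian algebra $\La$ is finite dimensional and connected. Let $\Ga_W$ be its completed Ginzburg dg algebra. Then $\Clu(Q,W)=\per\Ga_W/\Dfd(\Ga_W)$ with the object $\Ga_W$ is a $2$-Calabi-Yau pair, and $\Ga\simeq\Ga_W$ for the quotient enhancement, see~\cite{Am1,KY}.

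\begin{Proposition}\label{prop:ginzburg}
The fundamental class of $\Clu(Q,W)$ is represented by $(\partial_aW)$.
\end{Proposition}

\begin{proof}
The algebra $\Ga_W$ has generators $a$, $a^*$, $\theta_i$ in degrees $0$, $-1$, $-2$, with $da^*=\partial_aW$ and $d\theta=\sum[a,a^*]$ for $\theta=\sum\theta_i$. Its standard bimodule resolution represents $\La\Lt_{\Ga_W}\La$ by a complex $P_3\ra P_2\ra P_1\ra P_0$, where $P_2$ and $P_3$ are projective on the $a^*$ and on the $\theta_i$. The differential sends $\theta$ to $\sum[a,a^*]$ and $a^*$ to $\partial_aW\in I/I^2\subseteq P_1$. Hence $\Ho_3(\Ga_W,\La)=Z\theta$, and we may take $[\Ga_W]=\theta$.

The map $p_*$ is induced on $\Ho_1(\La,-)$ by the morphism $(P_3\ra P_2)\ra I/I^2$. Since $d\theta$ is the Hochschild boundary of $\pm\sum a^*\otimes a$, the class $\theta$ corresponds to the cycle $\theta\mp\sum a^*\otimes a$. Its image is $\mp\sum\partial_aW\otimes a$.
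\end{proof}

\begin{Theorem}\label{thm:closed}
Let $(\Clu,T)$ be an enhanced $2$-Calabi-Yau pair. Assume that $u\xi$ is represented by a closed form $(\partial_aW)$ for some unit $u\in Z$. Then $\La$ is the Jacobian algebra of $W$, and the pair is equivalent to $\Clu(Q,W)$. The assumption always holds if $I^2\cap[F,F]=[I,I]$.
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem:generate} the $\partial_aW$ generate the completion of $I$ as a closed ideal. Now apply Proposition~\ref{prop:ginzburg} and Theorem~\ref{thm:morita}. Under the last condition each almost closed $r$ has $\rho(r)\in[I,I]$, and so becomes closed after subtracting forms~\eqref{eq:boundary}.
\end{proof}

\subsection*{The graded case}

We call $\La$ \emph{positively graded} if the arrows of $Q$ can be given integer degrees such that $I$ is homogeneous and each oriented cycle has positive degree. Arrows of degree zero are allowed, and no grading on $\Clu$ is assumed.

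\begin{Theorem}\label{thm:graded}
Let $(\Clu,T)$ be a $2$-Calabi-Yau pair such that $\La=F/I$ is positively graded. Then the completion of $I$ is the Jacobian ideal of a potential, which is unique up to right equivalence.
\end{Theorem}

\begin{proof}
For a cycle $q=a_1\cdots a_\ell$ of degree $w$ put
$$
h_a(q)=\frac1w\sum_{q=q'aq''}\deg(q'')\,q''q' .
$$
Summation by parts yields
$$
\sum_a[a,h_a(q)]=q-\frac1w\sum_{i=1}^\ell\deg(a_i)\,a_i\cdots a_\ell a_1\cdots a_{i-1}.
$$
The last sum does not change if $q$ is rotated. Extending $h_a$ linearly we thus get $\sum[a,h_a(\rho)]=\rho$ for each combination of cycles $\rho$ in $[F,F]$.

If $u,v\in I$ are homogeneous, then $h_a(uv)$ is a combination of elements $u''vu'$ and $v''uv'$, where $u'au''$ is a path of $u$ and $v'av''$ is a path of $v$. These elements lie in $\mm I+I\mm$ because $I\subseteq\mm^2$. Now let $r$ represent $\xi$. Then the form $(r_a-h_a(\rho(r)))$ is closed, and its entries span $I/(\mm I+I\mm)$ by Lemma~\ref{lem:generate}. This proves existence.

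Let $W$ be any potential with this Jacobian ideal. Its homogeneous components $W_w$ have all derivatives in $I$, and $wW_w$ is cyclically equivalent to $\sum\deg(a)\,a\,\partial_aW_w$. Hence $W$ vanishes in $\La/[\La,\La]$. By the theorem of Hua and Zhou~\cite{HZ}, a Jacobi-finite potential of order at least three is determined up to right equivalence by its Jacobian algebra and its class in $\La/[\La,\La]$.
\end{proof}

\begin{Remark}
Theorem~\ref{thm:graded} is a finite dimensional counterpart of Bocklandt's theorem on graded $3$-Calabi-Yau algebras~\cite{Bo}. It fails in positive characteristic by the examples of Ladkani~\cite{La2}.
\end{Remark}

\section{Canonical algebras}

\noindent
Let $\XX$ be a weighted projective line with weights $p_1,\ldots,p_t\geq2$. The tilting bundle $T=\bigoplus_{0\leq\vec x\leq\vec c}\Oo(\vec x)$ has as endomorphism ring the canonical algebra $A$, see~\cite{GL}. By~\cite{Ke,BKL} the cluster category $\Clu(\XX)$ and $T$ form a $2$-Calabi-Yau pair. Its endomorphism algebra is the trivial extension
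$$
\La=A\oplus E,\qquad E=\Ext^1_\XX(T,\tau^-T).
$$
Placing $E$ in degree one makes $\La$ positively graded.

\subsection*{Three weights}

For $t=3$ the quiver of $\La$ consists of three arms $y_i=x_i^{p_i}$ and one arrow $\eta$ from their common end to their common start. By~\cite[\S3]{BKL} the ideal $I$ is generated by $R=y_1+y_2+y_3$ and the \emph{zero relations} $x_i^a\eta x_i^b$ with $a+b=p_i-1$.

\begin{Lemma}\label{lem:three}
If $t=3$, then $I^2\cap[F,F]=[I,I]$.
\end{Lemma}

\begin{proof}
Since $[F,I^2]\subseteq[I,I]$, the space $I^2/[I,I]$ is spanned by cycles $uqvq'$, where $u$ and $v$ are generators of $I$, and we may interchange $uq$ with $vq'$. Such a cycle contains $\eta$ at least twice. If $u=R$, it is a sum of paths starting with some $y_j\eta y_i\eta$, which contains two disjoint zero relations. Hence $I^2/[I,I]$ is spanned by classes $[u]$, obtained by cutting a cyclic word with at least two letters $\eta$ at the start of an occurrence $u$ of a zero relation. For disjoint occurrences we have $[u]=[v]$. It suffices to show that $[u]$ depends only on the cyclic word.

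The occurrences of the form $\eta x_i^{p_i-1}$ are pairwise disjoint. If the word contains $\eta$ at least three times, each occurrence is disjoint from one of these, namely from the one starting at the next $\eta$. In the word $\eta y_i\eta y_i$ the relation $x_i^a\eta x_i^b$ at one letter $\eta$ is disjoint from $x_i^{a'}\eta x_i^{b'}$ at the other whenever $|a-a'|\leq1$. Again all classes agree.

For $i\neq j$ the word $\eta y_i\eta y_j$ gives at most two classes. Their difference is
$$
\delta_{ij}=\eta y_i\eta y_j-y_i\eta y_j\eta\in I^2/[I,I].
$$
We have $\delta_{ij}=\delta_{ji}$ and $\delta_{ii}=0$. Moreover $\sum_i\delta_{ij}=[\eta,R\eta y_j]$ lies in $[F,I^2]$ and so vanishes. Thus any two of $\delta_{12},\delta_{13},\delta_{23}$ have sum zero, and all three are zero.
\end{proof}

\subsection*{At least four weights}

\begin{Lemma}\label{lem:four}
If $t\geq4$ and $\xi\in\HH_3(\La)$ is a fundamental class, then some multiple of $\xi$ by a central unit is represented by a closed form.
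\end{Lemma}

\begin{proof}
By Connes' exact sequence we need such a multiple to vanish in $\HC_3(\La)$. The element $\vec c-\vec\omega=\sum\vec x_i+(3-t)\vec c$ is not effective, hence $\Hom_\XX(T,\tau^-T)=0$. It follows that
$$
E\simeq\RHom_\XX(T,\tau^-T[1])\simeq\RHom_{A^e}(A,A^e)[2].
$$
Thus $\Ho_3(A,E)=0$, the space $\Ho_2(A,E)\simeq\HH^0(A)$ is spanned by one class $\epsilon$, and
\begin{equation}\label{eq:vdb}
\Hom_{A^e}(A,E)\ra\Ho_2(A,E\Lt_AE),\quad u\mapsto(1\otimes u)_*\epsilon,
\end{equation}
is bijective. The $w$-th derived tensor power of $E$ is $E^w=\RHom_\XX(T,\tau^{-w}T[w])$, so that $\Ho_j(A,E^w)=0$ for $j<w-1$.

The part of degree $w\geq1$ of Connes' complex of $\La$ is spanned by the cyclic tensors with $w$ entries from $E$. It is therefore the complex of coinvariants of a cyclic group of order $w$ on the Hochschild complex of $A$ with coefficients in $E^w$, shifted by $w-1$. Hence $\HC_n(\La)_w$ is a quotient of $\Ho_{n+1-w}(A,E^w)$. Since $A$ is triangular, $\HH_3(\La)_0=0=\HC_3(\La)_0$. We conclude that $\HC_3(\La)$ is concentrated in degree two, where it is a quotient of the right side of~\eqref{eq:vdb}, and that $\HH_3(\La)_1$ is spanned by $B\epsilon$.

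Write $\xi=\xi_1+\xi_2+\cdots$. The algebra $\La$ has minimal relations of degree zero, so $\xi_1\neq0$ by Lemma~\ref{lem:generate}. We may assume $\xi_1=B\epsilon$. Each $u\in\Hom_{A^e}(A,E)\subseteq E$ is central in $\La$. As $B$ is a derivation for the shuffle product~\cite[\S4.3]{Lo}, we have
$$
u\xi_1=B(u\epsilon)-B(u)\cdot\epsilon .
$$
The first term vanishes in $\HC_3(\La)$. The product $B(u)\cdot\epsilon$ arises by inserting $u$, with alternating signs, into a Hochschild cycle for $\epsilon$, and so represents $\pm(1\otimes u)_*\epsilon$. By~\eqref{eq:vdb} we can choose $u$ such that $\xi_2+u\xi_1$ vanishes in $\HC_3(\La)$. Then so does $(1+u)\xi$.
\end{proof}

\begin{Theorem}\label{thm:canonical}
Let $\XX$ be any weighted projective line. Each $2$-Calabi-Yau pair whose endomorphism algebra is isomorphic to $A\oplus E$ is equivalent to $(\Clu(\XX),T)$.
\end{Theorem}

\begin{proof}
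For $t\leq2$ the algebra is hereditary, and this is~\cite{KR2}. For $t\geq3$ the two lemmas and Theorem~\ref{thm:closed} show that each such pair, including $(\Clu(\XX),T)$, comes from a potential whose Jacobian ideal is the completion of $I$. These potentials are right equivalent by Theorem~\ref{thm:graded}, so their Ginzburg algebras are isomorphic.
\end{proof}

\begin{Remark}
Fu and Geng~\cite{FG} recognize $\Clu(\XX)$, for $t\leq3$, among the categories given by non-degenerate potentials. In Theorem~\ref{thm:canonical} the existence of a potential is part of the conclusion.
\end{Remark}

\section{Categories with the same cluster-tilted algebra}

\subsection*{Construction}

Fix $m\geq2$. The quiver $Q$ has a vertex $0$ and, for $i=1,\ldots,m$, vertices $1_i,2_i,3_i$ and arrows
$$
a_i,a_i'\colon1_i\ra2_i,\quad b_i,b_i'\colon2_i\ra3_i,\quad c_i,c_i'\colon3_i\ra1_i,\quad \alpha_i,\alpha_i'\colon2_i\ra0,\quad\beta_i\colon0\ra1_i .
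$$
Let $M_i=a_ib_ic_i+a_i'b_i'c_i'+a_ib_i'c_ia_i'b_ic_i'$. This is the potential of the once-punctured torus, whose Jacobian algebra is finite dimensional~\cite{La1}. For $\la\in(\CC^*)^m$ we put
$$
W_\la=\sum_{i=1}^m\left(\la_iM_i-a_i\alpha_i\beta_i-a_i'\alpha_i'\beta_i\right).
$$

\begin{Lemma}\label{lem:constant}
The Jacobian algebra $\La$ of $W_\la$ is finite dimensional and, up to isomorphism, independent of $\la$.
\end{Lemma}

\begin{proof}
After rescaling $\alpha_i$ and $\alpha_i'$, the $i$-th summand of $W_\la$ is $\la_i$ times a fixed potential. Distinct summands have no common arrow, so the Jacobian ideal is then independent of $\la$. Modulo the $\beta_i$ the vertex $0$ is a sink and the relations of all $M_i$ hold, so this quotient is finite dimensional. Since $\beta_ia_i=0=\beta_ia_i'$, an arrow $\beta_i$ can occur in a non-zero path only at its end. Hence $\La$ is finite dimensional.
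\end{proof}

\subsection*{Mutation in the vertex $0$}

The premutation~\cite{DWZ} of $W_\la$ is
$$
\sum_i\left(\la_iM_i-a_i[\alpha_i\beta_i]-a_i'[\alpha_i'\beta_i]\right)+\sum_{i,j}\left(d_{ij}+d_{ij}'\right),
$$
where $d_{ij}=[\alpha_i\beta_j]\beta_j^*\alpha_i^*$ and $d_{ij}'=[\alpha_i'\beta_j]\beta_j^*\alpha_i'^*$. Substitute $a_i+\beta_i^*\alpha_i^*$ for $a_i$ and $a_i'+\beta_i^*\alpha_i'^*$ for $a_i'$. This cancels $d_{ii}$ and $d_{ii}'$. A substitution for $[\alpha_i\beta_i]$ and $[\alpha_i'\beta_i]$ then removes all non-quadratic terms containing $a_i$ or $a_i'$. The reduced part is
$$
W'_\la=\sum_i\la_i(s_i+s_i'+h_i)+\sum_{i\neq j}(d_{ij}+d_{ij}'),
$$
where
$$
s_i=\beta_i^*\alpha_i^*b_ic_i,\qquad s_i'=\beta_i^*\alpha_i'^*b_i'c_i',\qquad h_i=\beta_i^*\alpha_i^*b_i'c_i\,\beta_i^*\alpha_i'^*b_ic_i' .
$$
Let $F'$ be the completed path algebra of the mutated quiver, $\mm$ its arrow ideal, $I_\la$ the closed Jacobian ideal of $W'_\la$, and $\La'_\la=F'/I_\la$.

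We call the cyclic words occurring in $W'_\la$ its \emph{terms}. They have the following property.
\begin{itemize}
\item[$(*)$] A path obtained by deleting one letter from a term occurs in no other term, and in no other position of the same term.
\end{itemize}
For $d_{ij}$ and $d_{ij}'$ this is clear since $i\neq j$. For the remaining terms disregard the letters $\beta_i^*$. Then $s_i$ has only unprimed letters, $s_i'$ has only primed letters, and in $h_i$ the two kinds alternate.

For a potential $V$ and a term $\gamma$ we denote by $V(\gamma)$ the coefficient of $\gamma$ in $V$ divided by its coefficient in $W'_\la$.

\begin{Lemma}\label{lem:proportional}
If all cyclic derivatives of $V$ lie in $I_\la$, then $V(\gamma)$ is independent of $\gamma$.
\end{Lemma}

\begin{proof}
Let $x$ be an arrow. Modulo $\mm^8$ write $\partial_xV$ as a combination of elements $q(\partial_yW'_\la)q'$ with paths $q,q'$. By $(*)$, a path obtained by deleting $x$ from a term arises only for $y=x$ and trivial $q,q'$. Hence $V(\gamma)$ is the same for all terms containing $x$. Now $s_i,s_i',h_i$ share the arrow $\beta_i^*$, while $d_{ij}$ and $d_{ij}'$ share an arrow with both $h_i$ and $h_j$.
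\end{proof}

\begin{Proposition}\label{prop:finite}
For each finite dimensional algebra $\Delta$, the set of $\la$ with $\La'_\la\simeq\Delta$ has finite image in $\PP^{m-1}$.
\end{Proposition}

\begin{proof}
Assume the contrary, and choose $N$ with $\operatorname{rad}^N\Delta=0$. Let $\mathcal{G}$ be the algebraic group of automorphisms of $F'/\mm^{N+1}$ fixing the vertices. Up to an inner automorphism, each isomorphism between two algebras $\La'_\la$ permutes the vertices, and if it fixes them it lifts to $\mathcal{G}$. Hence there is a $\mathcal{G}$-orbit which contains the image of $I_\la$ for infinitely many points of $\PP^{m-1}$. The set of all $\la$ giving a point of this orbit is constructible, and each such $\la$ satisfies $\mm^N\subseteq I_\la$. This set contains a smooth curve with a point $\la$ where the tangent vector $\dot\la$ is not proportional to $\la$.

Put $\dot W=\sum\dot\la_i(s_i+s_i'+h_i)$. The tangent space of the orbit is the image of the Lie algebra of $\mathcal{G}$. So there is a continuous derivation $\delta$ of $F'$, zero on the vertices and preserving $\mm$, such that
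$$
\partial_x\dot W\equiv\delta(\partial_xW'_\la)\equiv\partial_x(\delta W'_\la)\pmod{I_\la}
$$
for all arrows $x$. The second congruence is the chain rule. Thus Lemma~\ref{lem:proportional} applies to $V=\dot W-\delta W'_\la$. Let $\nu$ be the common value of the $V(\gamma)$.

Denote by $\delta_x$ the coefficient of $x$ in $\delta(x)$. By $(*)$, the number $(\delta W'_\la)(\gamma)$ is the sum of the $\delta_x$ over the letters of $\gamma$. The letters of $h_i$ are, with multiplicities, those of $s_i$ and $s_i'$ together. Therefore
$$
\nu=V(s_i)+V(s_i')-V(h_i)=\dot\la_i/\la_i
$$
for all $i$, contrary to the choice of $\la$.
\end{proof}

\begin{Theorem}\label{thm:family}
All categories $\Clu(Q,W_\la)$ have a cluster-tilting object with endomorphism algebra $\La$. The parameters $\la$ belonging to one triangle equivalence class have countable image in $\PP^{m-1}$. In particular, $\La$ belongs to uncountably many pairwise non-equivalent algebraic $2$-Calabi-Yau categories.
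\end{Theorem}

\begin{proof}
The first assertion is Lemma~\ref{lem:constant}. Mutation of a quiver with potential does not change its generalized cluster category~\cite{KY}. Hence $\Clu(Q,W_\la)$ contains a rigid object with endomorphism algebra $\La'_\la$. Rigid objects are determined by their indices~\cite{DK}, so each of these categories has only countably many of them up to isomorphism. Now apply Proposition~\ref{prop:finite}.
\end{proof}

\begin{Remark}
Mutation of cluster-tilting objects is compared with mutation of potentials in~\cite{BIRS}. By Lemma~\ref{lem:constant} and Proposition~\ref{prop:finite}, an isomorphism of $\End_\Clu(T)$ with a Jacobian algebra is not enough for the two mutations to agree. By Theorem~\ref{thm:closed} and~\cite{KY} it is enough that the potential represents the fundamental class.
\end{Remark}

\begin{Remark}
We have not determined which classes in $\HH_3(\La)$ occur as fundamental classes. In particular Amiot's conjecture, that every $2$-Calabi-Yau pair over $\CC$ comes from a potential, is not proved here in general. By Theorem~\ref{thm:closed} it would follow if each fundamental class vanished in $\HC_3(\La)$ after multiplication by a central unit.
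\end{Remark}

\end{document}
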